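\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Que}{Question}
\newtheorem{Thm}{Theorem}
\newtheorem{Corl}{Corollary}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Def}[Lm]{Definition}
\newtheorem{Prop}[Lm]{Proposition}
\newtheorem{Rem}[Lm]{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\XX{{\mathbb X}}
\def\ve{\varepsilon}
\def\La{\Lambda}
\def\De{\Delta}
\def\id{\operatorname{id}}
\def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}
\def\loss{\operatorname{loss}}

\title{Positive entropy for Finsler spheres with finitely many closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the round sphere of any dimension $m\ge 3$ is a
$C^\infty$-limit of Finsler metrics that have only finitely many closed
geodesics and whose geodesic flows have positive entropy with respect to the
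Liouville measure. Similarly, every ellipsoid in $\RR^{2m}$, $m\ge3$, is a
$C^\infty$-limit of convex hypersurfaces with exactly $m$ closed
characteristics and positive entropy.
\end{abstract}

\section{Introduction}

In 1973 Katok \cite{K1} found Finsler metrics on the sphere $S^m$, arbitrarily
close to the round one, with only $2\lfloor (m+1)/2\rfloor$ closed geodesics;
see also \cite{Z}. The simplest of these metrics have quasi-periodic geodesic
flows. Using the method of approximation by conjugation \cite{AK}, Katok showed
that a finite number of closed geodesics is also compatible with ergodicity.
This raises the problem of how complicated such a flow can be. Geodesic flows
are Reeb flows, and the following terminology is now usual, see \cite{CGG}.

\begin{Def}
A Reeb flow on a closed manifold is a \emph{pseudo-rotation} if it has only
finitely many closed orbits.
\end{Def}

In the lowest dimension there is a strong restriction. A smooth non-singular
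flow of positive entropy on a closed three-manifold has infinitely many closed
orbits, and their number grows exponentially with the period \cite{K3,LS}. In
particular, a Finsler surface with finitely many closed geodesics has zero
entropy. The proof uses that in this dimension every ergodic measure of
positive entropy is hyperbolic. In higher dimensions such a measure may have
zero Lyapunov exponents transverse to the flow, and the argument breaks down.

\begin{Que}\label{q.main}
Does every Reeb pseudo-rotation have zero topological entropy? In particular,
must a closed Finsler manifold with positive entropy carry infinitely many
closed geodesics?
\end{Que}

We answer both parts negatively, in every dimension not covered by the
restriction above.

\begin{Thm}\label{t.finsler}
Let $m\ge 3$. Every $C^\infty$-neighborhood of the round metric on $S^m$
contains a Finsler metric that has exactly $2\lfloor (m+1)/2\rfloor$ closed
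geodesics and whose geodesic flow has positive entropy with respect to the
Liouville measure.
\end{Thm}

The proof also controls the number of positive exponents.

\medskip
\noindent{\bf Addendum.} {\it Given $\ve>0$, the metric can be chosen so that
the geodesic flow has exactly $m-2$ positive Lyapunov exponents on a set of
Liouville probability greater than $1-\ve$.}
\medskip

The number $m-2$ is the largest possible. With $m-1$ positive exponents on a
set of positive measure one would have a non-atomic hyperbolic measure, and
hence infinitely many closed geodesics.

Theorem~\ref{t.finsler} and the Addendum are special cases of a statement about
contact forms.

\begin{Thm}\label{t.contact}
Let $(Y,\lambda)$ be a closed connected contact manifold of dimension
$2m-1\ge5$ with periodic Reeb flow. Assume that $\lambda$ is preserved by a
circle action whose generator is proportional to the Reeb field exactly along
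$N<\infty$ Reeb orbits. Then for every $\ve>0$ there are smooth functions $u$,
arbitrarily $C^\infty$-close to $1$, such that the Reeb flow of $u\lambda$
\begin{itemize}
\item has exactly $N$ closed orbits, and
\item has exactly $m-2$ positive Lyapunov exponents on a set of Liouville
probability greater than $1-\ve$.
\end{itemize}
In particular, this flow has positive entropy with respect to the Liouville
measure.
\end{Thm}

\begin{Corl}\label{c.convex}
Every ellipsoid in $\RR^{2m}$, $m\ge 3$, is a $C^\infty$-limit of strictly
convex hypersurfaces that have exactly $m$ closed characteristics and whose
Reeb flows have positive entropy with respect to the Liouville measure.
\end{Corl}

Let us compare these results with earlier ones. On the side of few closed
orbits, ergodic Reeb pseudo-rotations of $S^3$ are constructed in \cite{AGZ}.
The recent preprint \cite{Mix} gives topologically mixing ones on convex
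hypersurfaces in $\RR^4$. These flows have zero entropy. For Hamiltonian
pseudo-rotations of projective spaces, Ginzburg and G\"urel \cite{GG} proved
$C^0$-rigidity, which forces zero entropy, under an exponential Liouville
condition on the rotation vector.

On the side of positive entropy, Burago and Ivanov \cite{BI} obtained Finsler
perturbations of round spheres with positive metric entropy, without making the
number of closed geodesics finite. Herman \cite{H} constructed a minimal
diffeomorphism of positive entropy, outside the symplectic setting. The closest
result that we know is due to \c{C}ineli \cite{C}. He constructed Hamiltonian
diffeomorphisms with positive topological entropy and no horseshoes which look
like pseudo-rotations to Floer theory. That property does not require the
number of periodic points to be finite.

\medskip

Two direct attempts at Theorem~\ref{t.contact} run into difficulties. One can
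insert a chaotic map into a return map of a quasi-periodic flow, but then the
periodic orbits are out of control where the perturbation is cut off. One can
also take a very rapidly converging sequence of conjugates of quasi-periodic
flows, as in \cite{AK}, but then the limit is rigid and has zero entropy.

We take a limit of conjugates of one fixed irrational rotation, and the
convergence is only moderately fast. The $n$-th map has a tall tower. Along the
lower part of the tower it applies a strongly distorting symplectic map $G$ of a
ball, and along the upper part it undoes $G$. Inserting a tiny map $\kappa$ in
the middle replaces the identity $G^{-1}G$ by $G^{-1}\kappa G$. For a suitable
$\kappa$ the two distortions now multiply instead of cancelling. The next tower
runs through the previous one many times. We make such insertions during the
first half of these passages and undo them in reverse order during the second
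half. The new map is again conjugate to the rotation, also in the regions where
the insertions are cut off, and its rate of distortion is almost unchanged.

Several ingredients of this scheme come from elsewhere. Building each orbit
segment from repetitions of the previous one, up to a summable proportion of
the time, is the bookkeeping used for non-hyperbolic measures in \cite{GIKN}
and \cite[Section~2]{DG}. The inductive multiplication of hyperbolic blocks over
a rotation, with control of small angles, is due to Young \cite{Y}. Wang and
You \cite{WY} used the sensitivity of such products to very small perturbations
of smooth linear cocycles. Averaging the logarithm of a norm over rotations is
a classical device, see \cite{AB}, and undoing a perturbation by its mirror
image goes back to Wilson \cite{W}.

\subsubsection*{Open questions and consequences.}

The metrics in Theorem~\ref{t.finsler} are not reversible, just as Katok's are
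not. For reversible metrics the construction shows that positive entropy need
not be reflected in the closed geodesics.

\begin{Thm}\label{t.reversible}
Let $m\ge3$. Every $C^\infty$-neighborhood of the round metric on $S^m$
contains a reversible Finsler metric such that
\begin{itemize}
\item the geodesic flow has positive entropy with respect to the Liouville
measure;
\item its restriction to the closure of the union of the closed orbits has zero
topological entropy;
\item the closed geodesics have only $O(T^2)$ different lengths in $[0,T]$, as
$T\to\infty$.
\end{itemize}
\end{Thm}

Our perturbations are localized in phase space, which cannot be done among
Riemannian metrics. The following question remains open.

\begin{Que}
Is there a closed Riemannian manifold with positive topological entropy whose
number of closed geodesics grows subexponentially with the length?
\end{Que}

We also use cut-off functions in an essential way, and the flows that we obtain
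are not ergodic.

\begin{Que}
Can the metric in Theorem~\ref{t.finsler} be real-analytic? Can its geodesic
flow be Bernoulli?
\end{Que}

\subsubsection*{Organization of the paper.}

Sections~\ref{s.towers}--\ref{s.generation} deal with a model for the return
map. In Section~\ref{s.towers} we define towers and give conditions under which
a sequence of towers produces a map with positive exponents and no periodic
points. The first tower is built in Section~\ref{s.first}. In
Section~\ref{s.generation} we pass from one tower to the next. In
Section~\ref{s.final} we run the induction and place the resulting map in a
Reeb flow.

\subsubsection*{Standing notation}
\begin{itemize}
\item All maps, functions and metrics are $C^\infty$. Finsler metrics are
strongly convex, and are compared on the round unit tangent bundle. Closed
geodesics are counted as closed orbits of the geodesic flow. Lyapunov exponents
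are counted with multiplicity.
\item $\TT=\RR/\ZZ$ and $\XX=\TT\times\RR\times\CC^d$, $d\ge1$, with coordinates
$(\theta,I,z)$ and symplectic form $d\theta\wedge dI+\omega_0$. Here $\omega_0$
is the standard form of $\CC^d$. A Hamiltonian $S$ generates
$\dot\theta=\partial_IS$, $\dot I=-\partial_\theta S$, and the usual equation
for $z$. Its time-one map is $\varphi_S$.
\item $R^t(\theta,I,z)=(\theta+t\alpha,I,z)$ is the flow of $\alpha I$, and
$R=R^1$.
\item $B(s)\subset\CC^d$ is the open ball of radius $s$ about the origin, $\vol$
is Lebesgue measure, and $x^+=\max(x,0)$.
\end{itemize}

\section{Towers and positive exponents}\label{s.towers}

Until the end of Section~\ref{ss.local} we fix $\ve\in(0,1/5)$, an integer
$k\ge1$, a bounded open interval $U$, and a ball $B=B(r)$. We put
$$
X=\TT\times U\times B,\qquad \gamma=\frac1{k+1}.
$$
The construction depends on a large integer $q>\max(16,2/\ve)$. Constants
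$C,C_j$, and the meaning of ``large $q$'', may depend on $d,\ve,k,U,B$. They
never depend on the step $n$ of the construction, and the constants do not
depend on $q$.

\subsection{The rotation number}

Let $q_0=1$, $q_1=q$, and $q_{n+1}=q_n^2+q_{n-1}$. These are the denominators of
the convergents of the irrational number
$$
\alpha=\alpha(q)=[0;q,q_1,q_2,q_3,\dots]<1/q .
$$
Put $\delta_n=\dist(q_n\alpha,\ZZ)$. For $n\ge1$ we have
$q_n^2\le q_{n+1}\le 2q_n^2$, and the theory of continued fractions gives
\begin{equation}\label{e.cf}
\frac1{q_n+q_{n-1}}<\delta_{n-1}<\frac1{q_n},\qquad
\dist(j\alpha,\ZZ)\ge\delta_{n-1}\quad\text{for }0<j<q_n .
\end{equation}
Define
$$
w_n=\Big(1-\frac1{q_n}\Big)\delta_{n-1},\qquad
p_n=\Big\lfloor \frac{w_n}{2\delta_n}\Big\rfloor .
$$
From \eqref{e.cf} and $q_{n-1}\le q_n^{1/2}$ we get
\begin{equation}\label{e.w}
q_nw_n\ge 1-2q_n^{-1/2}.
\end{equation}
Also $q_{n+1}w_n-2\le 2p_n\le (q_{n+1}+q_n)/q_n$, and therefore
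\begin{equation}\label{e.p}
2p_n\ge\big(1-3q_n^{-1/2}\big)\frac{q_{n+1}}{q_n},\qquad
0<p_nq_n<q_{n+1},\qquad p_n\le 2q_n .
\end{equation}
We will often use that $q_n\ge q^{2^{n-1}}$. In particular, for each $a>0$ the
sum $\sum_{n\ge1} q_n^{-a}$ tends to zero as $q\to\infty$.

\subsection{Distortion and defect}

For a linear map $A$ of a Euclidean space, let $\sigma(A)$ be its $d$-th largest
singular value. Thus
\begin{equation}\label{e.minmax}
\sigma(A)=\max_{\dim V=d}\ \min_{v\in V,\,|v|=1}|Av|
=\min_{\operatorname{codim}V\le d-1}\|A|_V\| .
\end{equation}
The singular values of a symplectic linear map $A$ of $\CC^d$ come in pairs
$s,1/s$. Hence $\sigma(A)=\sigma(A^{-1})\ge1$.

\begin{Def}
Let $G$ be a symplectic diffeomorphism of $\CC^d$ with compact support in $B$,
and let $\La>0$. The \emph{defect} of $G$ with respect to $\La$ is
$$
\De(G,\La)=\frac1{\La\vol B}\int_B\big(\La-\log\sigma(DG(z))\big)^+\,dz .
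$$
\end{Def}

The integrand lies between $0$ and $\La$. Since $G$ preserves volume,
$\De(G^{-1},\La)=\De(G,\La)$. By Markov's inequality,
\begin{equation}\label{e.markov}
\vol\{z\in B:\log\sigma(DG(z))\ge\La/2\}\ge(1-2\De(G,\La))\vol B .
\end{equation}

\subsection{Sufficient conditions for positive exponents without periodic points}

Let $U_n$ be the open interval concentric with $U$ of length
$(1-\ve+1/q_n)|U|$. Let $B_n=B(r_n)$, where $r_n=(1-1/q_n)r$. The intervals
decrease with $n$ and the balls increase.

\begin{Def}\label{d.tower}
A \emph{tower of level $n$} is a quadruple $(h,G,A,\tau)$, where
\begin{itemize}
\item $h$ is a symplectic diffeomorphism of $\XX$, equal to the identity outside
$X$;
\item $G$ is a symplectic diffeomorphism of $\CC^d$ with compact support in
$B_n$;
\item $A\subset\TT$ is an open arc of length $w_n$, and $\tau$ is an integer with
$0<\tau<q_n$;
\item writing $D=A\times U_n\times B$, we have $h=\id$ on $D$ and
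$h=\id\times G$ on $R^\tau D$.
\end{itemize}
The sets $D$ and $R^\tau D$ are the \emph{marked floors}, and $hRh^{-1}$ is the
\emph{map of the tower}.
\end{Def}

By \eqref{e.cf}, the sets $R^jD$, $0\le j<q_n$, are pairwise disjoint. Note also
that $h$ maps each marked floor onto itself.

\begin{Prop}\label{p.criterion}
For each $n\ge1$ let $(h_n,G_n,A_n,\tau_n)$ be a tower of level $n$, with map
$f_n$ and marked floors $D_n$ and $R^{\tau_n}D_n$. Assume the following.
\begin{description}
\item{\bf 1)} Both marked floors of level $n+1$ are contained in $D_n$.
\item{\bf 2)} $f_{n+1}=\varphi_{E_n}\circ f_n$, where $E_n\colon\XX\to\RR$ has
compact support in $D_n\cup R^{\tau_n}D_n$.
\item{\bf 3)} $\sum_n 2^{n(j+1)}\|E_n\|_{C^j}<\infty$ for every $j$.
\item{\bf 4)} There are $c>0$ and numbers $\La_n\ge c\,q_n$ with
$\De(G_n,\La_n)\le2\ve$.
\end{description}
Then the maps $f_n$ converge in $C^\infty$ to a symplectic diffeomorphism $f$
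without periodic points. The points of $X$ where $f$ has at least $d$ positive
Lyapunov exponents form a set of volume at least $(1-5\ve)\vol X$.
\end{Prop}

\begin{proof}
Choose functions $\beta_l$ on $\RR$ with integral one, with compact support in
$(1-2^{1-l},1-2^{-l})$, and with $\|\beta_l\|_{C^j}\le C_j2^{l(j+1)}$. By 3), the
series
\begin{equation}\label{e.concat}
E^{(n)}(t,x)=\sum_{l\ge n}\beta_l(t)E_l(x)
\end{equation}
converges in $C^\infty(\RR\times\XX)$. Its flow at time $1-2^{-l}$ is
$\varphi_{E_l}\circ\dots\circ\varphi_{E_n}$. Let $e_n$ be its time-one map. It
follows that the maps $f_l$ converge to a symplectic diffeomorphism $f$, and that
$$
f=e_n\circ f_n\qquad\text{for every }n .
$$
Moreover $e_n\to\id$ in $C^1$. By 1) and 2), the flow of $E^{(n)}$ fixes every
point outside the two marked floors of level $n$. These floors are disjoint open
sets, so $e_n$ maps each of them onto itself.

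The sets $f_n^j(D_n)=h_n(R^jD_n)$, $0\le j<q_n$, are pairwise disjoint. For
$j=0$ and $j=\tau_n$ they are the marked floors. Consequently
\begin{equation}\label{e.floors}
\text{the sets } f^j(D_n)=f_n^j(D_n),\ \ 0\le j<q_n,\ \text{ are pairwise disjoint,}
\end{equation}
and
\begin{equation}\label{e.block}
f^{\tau_n}=e_n\circ(\id\times G_n)\circ R^{\tau_n}\qquad\text{on }D_n .
\end{equation}

Suppose that $f$ has a periodic orbit, and take $n$ such that $q_n$ exceeds its
period. By \eqref{e.floors} the orbit misses $D_n$. Hence it also misses
$R^{\tau_n}D_n=f^{\tau_n}(D_n)$, and so it is a periodic orbit of $f_n$. This is
impossible, because $f_n$ is conjugate to $R$.

We turn to the exponents. Put
$$
\Gamma_n=\{(\theta,I,z)\in D_n:\log\sigma(DG_n(z))\ge\La_n/2\},\qquad
Z_n=\bigcup_{0\le j<q_n}f^j(\Gamma_n).
$$
By \eqref{e.w}, \eqref{e.markov} and \eqref{e.floors},
$$
\vol Z_n\ge(1-2q_n^{-1/2})(1-\ve)(1-4\ve)\vol X .
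$$
So the set $Z\subset X$ of points that belong to infinitely many $Z_n$ has volume
at least $(1-5\ve)\vol X$. By \eqref{e.block} and 4), for large $n$,
\begin{equation}\label{e.lower}
\log\sigma\big(Df^{\tau_n}(y)\big)\ge c\,q_n/2-1\qquad\text{for }y\in\Gamma_n .
\end{equation}

The map $f$ preserves $X$ and its volume, and $Df^{\pm1}$ are bounded. Let $V(x)$
be the sum of the Oseledets spaces at $x$ with non-positive exponents. We use the
tempered form of Oseledets' theorem \cite{BP}: for almost every $x$ and every
$\eta>0$ there is $K>0$ such that
$$
\|Df^{\,l}|_{V(f^jx)}\|\le Ke^{\eta(l+|j|)}\qquad\text{for all }l\ge0,\ j\in\ZZ .
$$
Suppose that such a point $x\in Z$ has at most $d-1$ positive exponents, and take
$\eta=c/8$. For infinitely many $n$ there is $0\le j<q_n$ with
$y=f^{-j}x\in\Gamma_n$. The space $V(y)$ has codimension at most $d-1$, so
\eqref{e.minmax} gives $\log\sigma(Df^{\tau_n}(y))\le\log K+c\,q_n/4$. This
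contradicts \eqref{e.lower} for large $n$.
\end{proof}

\section{Circle actions with large distortion}\label{s.first}

The first tower must have a large distortion, although its map must be close to
$R$. We obtain it from a Hamiltonian circle action.

\begin{Prop}\label{p.first}
There is $\chi>0$, independent of $q$, such that for all large $q$ there is a
tower $(h_1,G_1,A_1,\tau_1)$ of level $1$, with map $f_1$, satisfying:
\begin{description}
\item{\bf (1)} $\De(G_1,\chi q^\gamma)\le\ve$;
\item{\bf (2)} $f_1=R\circ\varphi_{S_1}$, where $S_1\colon[0,1]\times\XX\to\RR$ has
compact support in $[0,1]\times X$ and $\|S_1\|_{C^k}\le Cq^{-\gamma}$.
\end{description}
\end{Prop}

\subsection{A distorting isotopy with a small Hamiltonian}

\begin{Lm}\label{l.seed}
There is $\chi>0$ with the following property. Let $q$ be large and
$M=\lfloor q^\gamma\rfloor$. There is a Hamiltonian $P(t,z)$, with compact support
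in $(0,1)\times B_1$, such that $\|P\|_{C^j}\le C_jM^{j-1}$ for all $j\ge0$ and
$\De(\varphi_P,\chi q^\gamma)\le\ve$.
\end{Lm}

\begin{proof}
Katok \cite{K2} constructed an ergodic area-preserving $C^\infty$ diffeomorphism
of the closed disc that has a positive Lyapunov exponent $\chi_0$ and is
infinitely tangent to the identity at the boundary. Rescale it and transport it,
by an area-preserving embedding, to a closed disc $\mathcal D\subset(0,1)^2$ with
$\vol(\mathcal D^d)>1-\ve/2$. Extend it by the identity. Every compactly
supported area-preserving diffeomorphism of the open square is the time-one map
of a Hamiltonian with compact support in $(0,1)\times(0,1)^2$. Let $p(t,\cdot)$ be
such a Hamiltonian for our map.

Take a closed square $\mathcal Q\subset(0,1)^2$ that contains $\mathcal D$ and the
supports of all the $p(t,\cdot)$. The flow of $p(t,z_1)+\dots+p(t,z_d)$ preserves
$\mathcal Q^d$. Multiply this sum by a function that equals one near
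$\mathcal Q^d$ and has compact support in $(0,1)^{2d}$. We get a Hamiltonian $P_0$
whose time-one map $\psi$ agrees on $\mathcal D^d$ with the product of $d$ copies
of Katok's map. Hence
$$
\frac1M\log\sigma(D\psi^M)\to\chi_0\qquad\text{almost everywhere on }\mathcal D^d .
$$

Extend $P_0$ periodically in $t$. On each cube $z_0+M^{-1}(0,1)^{2d}$, with
$z_0\in M^{-1}\ZZ^{2d}$, that is contained in $B_1$, put
$$
P(t,z)=M^{-1}P_0\big(Mt,M(z-z_0)\big),\qquad 0\le t\le1 .
$$
Put $P=0$ elsewhere. The bounds on the derivatives are clear. On each cube,
$\varphi_P$ is conjugate to $\psi^M$ by a homothety. As $q\to\infty$, the
proportion of $B$ covered by the cubes tends to one. Therefore, with
$\chi=\chi_0/2$ and $q$ large, $\log\sigma(D\varphi_P)\ge\chi q^\gamma$ outside a
subset of $B$ of volume at most $\ve\vol B$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.first}}

Take $P$ from Lemma~\ref{l.seed} and let $G_1=\varphi_P$. For $0\le\theta\le1/2$
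define
$$
\widetilde P(\theta,z)=
\begin{cases}4P(4\theta-1/2,\,z),&1/8\le\theta\le3/8,\\ 0,&\text{otherwise.}\end{cases}
$$
Extend $\widetilde P$ to $\TT\times\CC^d$ as an odd function of $\theta$. Fix a
function $\zeta$ with compact support in $U$ that equals one on the concentric
interval of length $(1-\ve/2)|U|$. This interval contains $U_1$. For large $q$ we
have $\|\zeta'\|_{C^0}\|\widetilde P\|_{C^0}\le1/2$. Then the equation
\begin{equation}\label{e.K}
I=K-\zeta(K)\,\widetilde P(\theta,z)
\end{equation}
defines a smooth function $K$ on $\XX$, and $K=I$ outside a compact subset of $X$.
The difference $K-I$ is a fixed smooth function of $I$ and $\widetilde P$. So the
chain rule gives $\|K-I\|_{C^k}\le CM^k$.

We claim that the flow $\varphi^t_K$ has period one. Differentiating
\eqref{e.K} gives
$$
dK=\frac{dI+\zeta(K)\,d\widetilde P}{\nu},\qquad
\nu=1-\zeta'(K)\widetilde P\ge\frac12 .
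$$
Thus $\dot\theta=1/\nu>0$, and we may use $\theta$ as a parameter on an orbit. The
function $K$ is constant on the orbit, and $z(\theta)$ follows the time-dependent
Hamiltonian $\zeta(K)\widetilde P(\theta,\cdot)$. Since
$\widetilde P(1-\theta,\cdot)=-\widetilde P(\theta,\cdot)$, the curve
$z(1-\theta)$ solves the same equation. The two curves agree at $\theta=1/2$, so
$z(1-\theta)=z(\theta)$. In particular $z(1)=z(0)$. As $I=K$ at $\theta=0$, the
orbit closes after one turn. Its period is
$$
\int_0^1\nu\,d\theta=1-\zeta'(K)\int_0^1\widetilde P(\theta,z(\theta))\,d\theta=1,
$$
because the last integrand changes sign under $\theta\mapsto1-\theta$. This proves
the claim.

Define $h_1(\theta,I,z)=\varphi_K^\theta(0,I,z)$. Each orbit crosses
$\{\theta=0\}$ transversally and once per period, so $h_1$ is a diffeomorphism. It
conjugates translation by $t$ in $\theta$ to $\varphi^t_K$. It is the identity
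outside $X$ and on $\{|\theta|<1/8\}$. Hence, near $\{\theta=\theta_0\}$, it is a
translation followed by $\varphi_K^{\theta_0}$, and so it is symplectic. On the
levels $K\in U_1$ we have $\zeta(K)=\nu=1$. It follows that
$$
h_1=\id\times G_1\qquad\text{on }\{|\theta-1/2|<1/8\}\times U_1\times B .
$$
Let $A_1$ be the arc of length $w_1$ centered at $0$, and let
$\tau_1=\lfloor q/2\rfloor$. For large $q$ we have $A_1\subset(-1/8,1/8)$ and
$A_1+\tau_1\alpha\subset(3/8,5/8)$. Thus $(h_1,G_1,A_1,\tau_1)$ is a tower, and
(1) holds.

The map of this tower is $f_1=\varphi_K^\alpha$. The path
$R^{-t}\circ\varphi_K^{\alpha t}$ is generated by $S_1=\alpha\,(K-I)\circ R^t$, and
$\|S_1\|_{C^k}\le CM^k/q\le Cq^{-\gamma}$. This gives (2). \hfill$\Box$

\section{Generation of towers}\label{s.generation}

We first state the two results of this section. The first takes place in the
ball and says that tiny perturbations prevent the cancellation of $G$ with
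$G^{-1}$. The second is the inductive step.

Call a function $Q$ on $\CC^d$ a \emph{$\rho$-small quadratic} if $Q(0)=0$ and its
Hamiltonian vector field is $z\mapsto isz+w$, where $0\le s\le\rho$ and
$|w|\le2\rho$.

\begin{Prop}\label{p.glue}
Let $G$ be a symplectic diffeomorphism with compact support in $B(r')$. Let
$\La>0$, let $p\ge1$ be an integer, and let $0<\rho\le1/2$. Let $b$ be a function
with compact support in $B$ that equals one on $B(r'+5p\rho)$. Then there are
$\rho$-small quadratics $Q_1,\dots,Q_{2p-1}$ such that, with
$\kappa_l=\varphi_{bQ_l}$, the map
\begin{equation}\label{e.word}
G'=(G^{-1}\kappa_{2p-1}G)\,\kappa_{2p-2}\cdots(G^{-1}\kappa_3G)\,\kappa_2\,(G^{-1}\kappa_1G)
\end{equation}
satisfies
$$
\De(G',2p\La)\le\De(G,\La)+\frac{\vol(B\setminus B(r'))}{\vol B}
+\frac{C\log(1/\rho)}{\La}.
$$
Here $C$ depends only on $d$ and $r$.
\end{Prop}

\begin{Prop}\label{p.step}
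Let $q$ be large. Let $(h,G,A,\tau)$ be a tower of level $n$, with map $f$ and
marked floors $D$ and $R^\tau D$, and let $\La>0$. Then there is a tower
$(h',G',A',\tau')$ of level $n+1$, with map $f'$, such that:
\begin{description}
\item{\bf (1)} both of its marked floors are contained in $D$;
\item{\bf (2)} $f'=\varphi_E\circ f$, where $E$ has compact support in
$D\cup R^\tau D$;
\item{\bf (3)} $\|E\|_{C^j}\le C_j\,q_n^{4j}\exp(-q_n^{\gamma/2})$ for all $j$;
\item{\bf (4)} $\De(G',2p_n\La)\le\De(G,\La)+2d/q_n+Cq_n^{\gamma/2}/\La$.
\end{description}
\end{Prop}

\begin{Rem}
The bound in {\rm(3)} does not involve the derivatives of $h$ or of $G$, which
will be exponentially large in $q_n$. This is why we perturb only on the marked
floors.
\end{Rem}

\subsection{A small rotation between two linear maps}

For symplectic linear maps $A,A'$ of $\CC^d$ and $s\in\RR$, put
$$
\loss(A,s,A')=\big(\log\sigma(A)+\log\sigma(A')-\log\sigma(Ae^{is}A')\big)^+ .
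$$

\begin{Lm}\label{l.linear}
For all $A$, $A'$ and $0<\rho\le1$,
$$
\frac1\rho\int_0^\rho\loss(A,s,A')\,ds\le d\,\big(\log(1/\rho)+3\big).
$$
\end{Lm}

\begin{proof}
By the Cartan decomposition of the symplectic group, $A=u_1au_2$ with $u_1,u_2$
unitary. Here $a$ preserves $\RR^d$ and $i\RR^d$, and expands every vector of
$\RR^d$ by a factor at least $\sigma(A)$. Write $A'=u_1'a'u_2'$ in the same way,
and let $u=u_2u_1'$. Then $\sigma(Ae^{is}A')=\sigma(a\,e^{is}u\,a')$.

The real matrix $T_s=\operatorname{Re}(e^{is}u)$ has norm at most one. Hence its
smallest singular value is at least $|\det T_s|$. For $x\in\RR^d$ we obtain
$$
|a\,e^{is}u\,a'x|\ge\sigma(A)\,|T_sa'x|\ge\sigma(A)\,\sigma(A')\,|\det T_s|\,|x| .
$$
By \eqref{e.minmax}, $\loss(A,s,A')\le-\log|\det T_s|$.

Now $2T_s=e^{-is}(e^{2is}u\bar u^{-1}+1)\bar u$. Let
$e^{2i\phi_1},\dots,e^{2i\phi_d}$ be the eigenvalues of the unitary matrix
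$u\bar u^{-1}$. Then
$$
|\det T_s|=\prod_{j=1}^d|\cos(s+\phi_j)| .
$$
Since $|\cos y|\ge\frac2\pi\dist(y,\frac\pi2+\pi\ZZ)$, the mean of $-\log|\cos y|$
over an interval of length $\rho$ is at most $\log(\pi/\rho)+1$. The lemma
follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p.glue}}

Let $s\in[0,\rho]$ and $|v|\le\rho$. The time-one map of the field $isz+w$ is
$z\mapsto e^{is}z+w\int_0^1e^{ist}dt$, and the integral has modulus at least
$1/2$. Hence $z\mapsto e^{is}z+v$ is the time-one map of a $\rho$-small quadratic
$Q$. Along the flow of $Q$, the norm $|z|$ grows with speed at most $2\rho$.
Therefore
\begin{equation}\label{e.affine}
\varphi_{bQ}(z)=e^{is}z+v\qquad\text{for }z\in B(r'+2p\rho).
\end{equation}

Let $F_l=G^{-1}$ for odd $l$ and $F_l=G$ for even $l$. We choose the parameters
$(s_l,v_l)$ of $\kappa_l$ one after the other, and put
$$
V_1=G,\qquad V_{l+1}=F_l\circ\kappa_l\circ V_l .
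$$
Then $G'=V_{2p}$. The maps $G^{\pm1}$ preserve every ball $B(s)$ with $s\ge r'$. By
induction, $V_l(B(r'))\subset B(r'+(l-1)\rho)$, so \eqref{e.affine} applies on
this set.

Assume that $V_l$ has been chosen. For $z\in B(r')$ consider
$$
\ell(z,s,v)=\loss\big(DF_l(e^{is}V_l(z)+v),\,s,\,DV_l(z)\big).
$$
Fix $z$ and $s$, and let $v$ be uniformly distributed in $B(\rho)$. Then
$y=e^{is}V_l(z)+v$ is uniformly distributed in a ball of radius $\rho$. This ball
lies in the ball of radius $(r+1)\rho$ about $V_l(z)$, which does not depend on
$s$. The loss is non-negative, so its mean over the small ball is at most
$(r+1)^{2d}$ times its mean over the large one. Now average over $s\in[0,\rho]$,
and apply Lemma~\ref{l.linear} for each fixed $y$ in the large ball. We find that
the mean of $\ell(z,s,v)$ over $(s,v)$ is at most $C\log(1/\rho)$, for every $z$.
By Fubini's theorem we can choose $(s_l,v_l)$ so that
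$\ell_l=\ell(\cdot,s_l,v_l)$ satisfies
\begin{equation}\label{e.loss}
\int_{B(r')}\ell_l\,dz\le C\log(1/\rho)\vol B .
\end{equation}

For $z\in B(r')$ put $z_0=z$ and $z_l=\kappa_lV_l(z)$. By the chain rule and the
definition of the loss,
$$
\log\sigma(DV_{l+1}(z))\ge\log\sigma(DV_l(z))+\log\sigma(DF_l(z_l))-\ell_l(z).
$$
Summing over $l$, and recalling that $F_0=G$, we get
$$
\big(2p\La-\log\sigma(DG'(z))\big)^+\le
\sum_{l=0}^{2p-1}\big(\La-\log\sigma(DF_l(z_l))\big)^++\sum_{l=1}^{2p-1}\ell_l(z).
$$
Each map $z\mapsto z_l$ is a volume-preserving injection of $B(r')$ into $B$. So
each term of the first sum has integral at most $\La\,\De(G,\La)\vol B$. The terms
of the second sum are controlled by \eqref{e.loss}. On $B\setminus B(r')$ the
left-hand side is at most $2p\La$. Integrating over $B$ and dividing by
$2p\La\vol B$ proves the proposition. \hfill$\Box$

\subsection{Proof of Proposition~\ref{p.step}}

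Write $p=p_n$ and $\rho=\exp(-q_n^{\gamma/2})$.

\subsubsection*{The new map of the ball.}
We have $r_{n+1}-r_n\ge r/(2q_n)$. Choose $b$ with compact support in $B_{n+1}$,
equal to one on $B(r_n+r/(4q_n))$, and with $\|b\|_{C^j}\le C_jq_n^j$. By
\eqref{e.p}, for large $q$ we have $\rho\le 1/2$ and $5p\rho\le r/(4q_n)$. Apply
Proposition~\ref{p.glue} with $r'=r_n$. It gives quadratics $Q_l$ and a map $G'$
with compact support in $B_{n+1}$. Since $\vol(B\setminus B_n)\le(2d/q_n)\vol B$,
item (4) holds.

\subsubsection*{The new floors.}
We have $q_n\alpha\equiv\pm\delta_n \pmod 1$ and $2p\,\delta_n\le w_n$. So there is
an open arc $J$ of length $\delta_n$ such that the arcs $J+iq_n\alpha$,
$0\le i<2p$, are disjoint and lie in $A$. Put $\widehat D=J\times U_n\times B$.
Since the sets $R^jD$, $0\le j<q_n$, are disjoint, so are the sets
\begin{equation}\label{e.newfloors}
R^j\widehat D,\qquad 0\le j<2pq_n .
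\end{equation}
Let $A'$ be the arc of length $w_{n+1}$ concentric with $J$. Put
$D'=A'\times U_{n+1}\times B$ and $\tau'=pq_n$. Then $0<\tau'<q_{n+1}$ by
\eqref{e.p}. Both $D'$ and $R^{\tau'}D'$ lie in $D$, which is item (1).

The components of $J\setminus A'$ have length
$\delta_n/(2q_{n+1})\ge1/(16q_n^4)$. Those of $U_n\setminus U_{n+1}$ have length at
least $|U|/(4q_n)$. Hence there is a function $a(\theta,I)$ with compact support in
$J\times U_n$, equal to one on $A'\times U_{n+1}$, and with
$\|a\|_{C^j}\le C_jq_n^{4j}$.

\subsubsection*{The new conjugacy.}
Extend the list of quadratics by its mirror image:
$$
Q_{2p}=0,\qquad Q_{4p-l}=-Q_l\quad(1\le l<2p).
$$
For $1\le l<4p$, let $\hat\kappa_l$ be the time-one map of the Hamiltonian
$a(\theta,I)\,b(z)\,Q_l(z)$ on $\XX$. It has compact support in $\widehat D$, and it
equals $\id\times\varphi_{bQ_l}$ on $D'$. The map $\widehat G=\id\times G$ commutes
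with $R$ and preserves $\widehat D$ and $D'$. Define maps $u_l$ and times $t_l$ by
$$
\begin{array}{lll}
u_l=\hat\kappa_l,&\quad t_l=iq_n,&\quad\text{if }l=2i,\\[2pt]
u_l=\widehat G^{-1}\hat\kappa_l\widehat G,&\quad t_l=iq_n+\tau,&\quad\text{if }l=2i+1 .
\end{array}
$$
Then $0<t_1<\dots<t_{4p-1}<2pq_n$. Each $u_l$ has compact support in $\widehat D$,
and $u_{4p-l}=u_l^{-1}$.

Let $W_j=u_l\circ\dots\circ u_1$, where $l$ is the largest index with $t_l\le j$,
and let $W_j=\id$ if $j<t_1$. By the mirror symmetry,
\begin{equation}\label{e.closing}
W_j=\id\qquad\text{for }j\ge t_{4p-1}.
\end{equation}
Since $\tau'=t_{2p}$, formula \eqref{e.word} shows that $W_{\tau'}=\id\times G'$ on
$D'$.

Define $g=R^jW_jR^{-j}$ on each of the sets \eqref{e.newfloors}, and $g=\id$
elsewhere. This is a symplectic diffeomorphism. It is the identity on $D'$ and
equals $\id\times G'$ on $R^{\tau'}D'$. Both sets lie in $D$, where $h=\id$.
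Therefore $h'=h\circ g$ makes $(h',G',A',\tau')$ a tower of level $n+1$.

\subsubsection*{The size of the perturbation.}
Let $e=gRg^{-1}R^{-1}$, so that $f'=(heh^{-1})\circ f$. By \eqref{e.closing}, both
$g$ and $RgR^{-1}$ are supported in the sets \eqref{e.newfloors} with $j\ge1$. On
such a set, $e=R^jW_jW_{j-1}^{-1}R^{-j}$. Thus $e=R^{t_l}u_lR^{-t_l}$ on
$R^{t_l}\widehat D$, and $e=\id$ outside these $4p-1$ sets.

If $l$ is even, then $R^{t_l}\widehat D\subset D$, where $h=\id$. If $l$ is odd,
then $R^{t_l}\widehat D\subset R^\tau D$, where $h=\widehat G$. In both cases $h$
preserves $R^{t_l}\widehat D$, and on this set
$$
heh^{-1}=R^{t_l}\hat\kappa_lR^{-t_l}.
$$
Consequently $heh^{-1}=\varphi_E$, where
$$
E=\sum_{l=1}^{4p-1}(a\,b\,Q_l)\circ R^{-t_l}.
$$
The terms have disjoint supports in $D\cup R^\tau D$, and each has $C^j$-norm at
most $C_jq_n^{4j}\rho$. This proves (2) and (3). \hfill$\Box$

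\section{Final construction}\label{s.final}

\subsection{The local statement}\label{ss.local}

\begin{Thm}\label{t.local}
Fix $d,\ve,k,U,B$ as in Section~\ref{s.towers}. For all large $q$ there is a
Hamiltonian $S\colon[0,1]\times\XX\to\RR$, with compact support in
$(0,1)\times\overline X$, such that for $\alpha=\alpha(q)$ the map
$f=R\circ\varphi_S$
\begin{itemize}
\item has no periodic points, and
\item has exactly $d$ positive Lyapunov exponents on a subset of $X$ of volume at
least $(1-5\ve)\vol X$.
\end{itemize}
Moreover, $\|S\|_{C^k}\to0$ as $q\to\infty$.
\end{Thm}

\begin{proof}
Start with the tower of Proposition~\ref{p.first} and $\La_1=\chi q^\gamma$. Apply
Proposition~\ref{p.step} repeatedly, with $\La_{n+1}=2p_n\La_n$. We get towers of
all levels and functions $E_n$ that satisfy conditions 1) and 2) of
Proposition~\ref{p.criterion}. Since $2^n\le q_n$,
\begin{equation}\label{e.sum}
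\sum_n2^{n(j+1)}\|E_n\|_{C^j}\le C_j\sum_nq_n^{5j+1}\exp(-q_n^{\gamma/2}).
\end{equation}
The right-hand side is finite, which gives 3). It also tends to zero as
$q\to\infty$.

By \eqref{e.p}, for large $q$,
$$
\frac{\La_n}{q_n}\ge\frac{\La_1}{q}\prod_{l\ge1}\big(1-3q_l^{-1/2}\big)
\ge\frac{\La_1}{2q}=:c .
$$
In particular $\La_n\ge\frac\chi2q^\gamma(q_n/q)\ge\frac\chi2q_n^\gamma$. Item (4)
of Proposition~\ref{p.step} now gives, for large $q$,
$$
\De(G_n,\La_n)\le\ve+\sum_{l\ge1}\Big(\frac{2d}{q_l}+Cq_l^{-\gamma/2}\Big)\le2\ve .
$$
This is condition 4). Let $f$ be the limit map given by
Proposition~\ref{p.criterion}.

The exponents of $f$ come in opposite pairs, so at most $d+1$ of them are
positive. If $d+1$ were positive on a set of positive volume, then $f$ would have
an invariant probability measure with no zero exponent. By \cite{K3}, a $C^2$
diffeomorphism of a closed manifold with such a measure has a periodic point. This
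applies here, because $f=R$ outside $X$ and so we may make the coordinates $I,z$
periodic with a large period. As $f$ has no periodic points, ``at least $d$'' in
Proposition~\ref{p.criterion} means ``exactly $d$'' almost everywhere.

Finally, with the notation \eqref{e.concat},
$$
R^{-1}\circ f=(R^{-1}\circ\varphi_{E^{(1)}}\circ R)\circ\varphi_{S_1}.
$$
To obtain $S$, run $S_1$ and then $E^{(1)}(t,R(\cdot))$, using fixed
reparametrizations of time that are constant near the endpoints. The norm
$\|S\|_{C^k}$ tends to zero by Proposition~\ref{p.first} and \eqref{e.sum}.
\end{proof}

\subsection{Proof of Theorem~\ref{t.contact}}\label{ss.contact}

Put $d=m-2$. Fix $k\ge2$ and $\ve\in(0,1/5)$. We will obtain probability greater
than $1-7\ve$, which suffices since $\ve$ is arbitrary.

\subsubsection*{Coordinates.}
Multiplying $\lambda$ by a constant, we may assume that the Reeb flow is an
effective action of $\TT$. It commutes with the given circle action, and together
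they generate a two-dimensional torus of diffeomorphisms. Choose a circle in this
torus complementary to the Reeb circle, and let $\xi$ be its generator. We obtain
an effective action of $\TT^2$ with exactly $N$ one-dimensional orbits and no fixed
points. Since $Y$ is connected, the action is free on an open set of full measure.

Identify $Y$ with the level $H=1$ in the symplectization $(0,\infty)\times Y$,
where $H$ is the first coordinate and $\omega=-d(H\lambda)$. The torus action is
generated by the Hamiltonians $H$ and $I=H\lambda(\xi)$. We use the local normal
form of a Hamiltonian torus action \cite{GS}. It says that a free orbit has an
invariant neighborhood with coordinates $(t,\theta,H,I,z)$, where
$(t,\theta)\in\TT^2$ and $z\in\CC^d$, in which the torus acts by translations of
$(t,\theta)$ and
$$
\omega=dt\wedge dH+d\theta\wedge dI+\omega_0 .
$$
In these coordinates the Liouville measure of $Y$ is a constant multiple of
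$dt\,d\theta\,dI\,dz$.

Apply Vitali's covering theorem in the coordinates $(I,z)$. It gives finitely many
disjoint compact sets
$$
\TT^2\times\overline{U^i}\times\overline{B^i}\subset Y,
$$
each lying in one chart, with total Liouville probability greater than $1-\ve$.
Here $U^i$ is an interval and $B^i$ is a ball, which we center at the origin by
translating the coordinate $z$. For some $a>0$, the thickenings of these sets by
$|H-1|\le a$ are still disjoint and contained in the charts. We call their
interiors \emph{boxes}.

\subsubsection*{The hypersurface.}
Take $q$ so large that Theorem~\ref{t.local} applies to every pair $(U^i,B^i)$. The
number $\alpha=\alpha(q)$ is the same for all of them. Let $S^i$ and $f_{(i)}$ be
the resulting Hamiltonians and maps. Fix a function $\zeta_0$ with compact support
in $(1-a,1+a)$ that equals one near $1$. In the $i$-th box put
\begin{equation}\label{e.F}
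F=H+\alpha I+\zeta_0(H)\,S^i(t,\theta-\alpha t,I,z),\qquad 0\le t\le1,
\end{equation}
and outside the boxes put $F=H+\alpha I$. This function is smooth, because $S^i$
has compact support in $(0,1)\times\TT\times\overline{U^i}\times\overline{B^i}$.

As $q\to\infty$, $F$ converges to $H$ in $C^k$ on $\{1/2\le H\le2\}$. So for large
$q$ the level $\Sigma=\{F=1\}$ in this region is the graph $H=u(y)$ of a smooth
function on $Y$, and $u\to1$ in $C^k$. We may also assume that $\zeta_0(H)=1$ near
$\Sigma$. Projection to $Y$ identifies the Reeb flow of $u\lambda$ with a time
change of the Hamiltonian flow of $F$ on $\Sigma$. The factor of this time change
tends uniformly to one.

\subsubsection*{Closed orbits.}
Outside the boxes the Hamiltonian flow moves points along a dense one-parameter
subgroup of $\TT^2$, and this part of $\Sigma$ is invariant. An orbit there is
closed if and only if its $\TT^2$-orbit is one-dimensional. There are exactly $N$
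such orbits on the level $H+\alpha I=1$, and none of them meets a box.

In the $i$-th box, $\Sigma$ is parametrized by $(t,\theta,I,z)$, and $\dot t=1$. The
point $(\theta,I,z)$ follows the Hamiltonian $\alpha I+S^i(t,R^{-t}(\cdot))$, whose
flow is $R^t\circ\varphi_{S^i}^t$. Hence the return map to $\{t=0\}$ is $f_{(i)}$,
which has no periodic points. So the Reeb flow of $u\lambda$ has exactly $N$ closed
orbits.

\subsubsection*{Exponents and entropy.}
The return times are bounded and bounded away from zero. Hence at almost every
point of a box the flow has as many positive exponents as the return map. The
Liouville volume of an invariant subset of a box is the integral of the return time
over its intersection with $\{t=0\}$, with respect to $|\omega^{m-1}|$. As
$q\to\infty$, the return times tend uniformly to one and the total volume tends to
that of $(Y,\lambda)$. Since $(1-\ve)(1-5\ve)>1-6\ve$, for large $q$ the flow has
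exactly $d=m-2$ positive exponents on a set of probability greater than $1-7\ve$.

By Pesin's formula \cite{BP}, the entropy of the Liouville measure is the integral
of the sum of the positive exponents, so it is positive. The function $u$ is smooth
and $k$ was arbitrary, so $u$ can be taken in any $C^\infty$-neighborhood of $1$.
\hfill$\Box$

\subsection{Finsler spheres and convex hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{t.finsler} and the Addendum]
Scale the round metric so that great circles have length one. Let $Y$ be its unit
cotangent bundle, with the tautological form. The symplectization is $T^*S^m$
without the zero section, and $H$ is the norm of a covector.

Let $\mu=\lfloor(m+1)/2\rfloor\ge2$, and write $\RR^{m+1}$ as $\CC^\mu$ or
$\CC^\mu\oplus\RR$. Let the circle act on $\CC^\mu$ with weights $1,2,\dots,\mu$, and
lift this action to $Y$. Its generator is proportional to the Reeb field exactly
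along the oriented great circles that lie in invariant two-planes. The weights are
positive and distinct, so the only invariant two-planes are the $\mu$ complex
coordinate lines. Thus Theorem~\ref{t.contact} applies with $N=2\mu$.

If $u$ is $C^2$-close to $1$, the hypersurface $H=u$ meets each cotangent space in a
strongly convex hypersurface around the origin. It is therefore the unit cotangent
bundle of a Finsler metric, whose geodesic flow is the Reeb flow of $u\lambda$. This
metric tends to the round one as $u\to1$ in $C^\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.convex}]
After an affine symplectic change of coordinates, the ellipsoid is
$\sum_j c_j|z_j|^2=1$. By approximation we may assume that the $c_j$ are rational,
so that the Reeb flow is periodic. Let the circle act diagonally with integer
weights $n_j$ such that the ratios $n_j/c_j$ are distinct. Its generator is
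proportional to the Reeb field exactly along the $m$ coordinate circles. Apply
Theorem~\ref{t.contact}, identifying the symplectization with
$\RR^{2m}\setminus\{0\}$. A hypersurface $C^2$-close to an ellipsoid is strictly
convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.reversible}]
We keep the setting of the proof of Theorem~\ref{t.finsler}. The geodesic flow maps
cotangent fibers to fibers only at times $0$ and $1/2$ modulo one, when it is induced
by $\pm\id$. A rotation with weights $1,2,\dots$ is never $-\id$. So the two circles
already define an effective action of $\TT^2$, and we may take for $I$ the momentum
of the rotation. The map $\iota$ that changes the sign of covectors is
anti-symplectic, preserves $H$, and changes the sign of $I$.

Fix $\eta>0$ such that $\{I>\eta H\}$ is not empty. Choose an even smooth function
$\phi$ with $\phi(x)=|x|$ for $|x|\ge\eta$ and $\phi''>0$ on $(-\eta,\eta)$. Put
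$$
F_0=H\,\big(1+\alpha\,\phi(I/H)\big).
$$
This function is $\iota$-invariant and equals $H+\alpha I$ on $\{I>\eta H\}$. Take
one box with closure in that region. Define $F$ by \eqref{e.F} in the box, by
$F=F\circ\iota$ in the image of the box under $\iota$, and by $F=F_0$ elsewhere. For
large $q$ the level $\{F=1\}$ defines a reversible Finsler metric, as close to the
round one as we wish. As in Section~\ref{ss.contact}, its geodesic flow has positive
Liouville entropy and no closed orbit in the two boxes.

Outside the two boxes, $F$ is homogeneous of degree one, so its flow is the geodesic
flow. It translates each $\TT^2$-orbit with velocity
$$
(v_1,v_2)=\big(1+\alpha(\phi(x)-x\phi'(x)),\ \alpha\phi'(x)\big),\qquad x=I/H .
$$
Every ergodic measure on this compact invariant set lives on one $\TT^2$-orbit and
has zero entropy. By the variational principle the set has zero topological entropy,
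and it contains all closed orbits.

It remains to count lengths. The $2\mu$ one-dimensional $\TT^2$-orbits and their
iterates give $O(T)$ lengths in $[0,T]$. All other points have finite stabilizers in
$\TT^2$. Only finitely many stabilizers occur, so their orders divide a fixed integer
$n_0$. A closed geodesic of length $L$ through such a point therefore gives an integer
vector $n_0L\,(v_1,v_2)$. The slope $v_2/v_1$ equals the irrational number
$\pm\alpha$ for $|x|\ge\eta$. On $(-\eta,\eta)$ it is strictly increasing, because its
derivative is $\alpha\phi''(1+\alpha\phi)/v_1^2$. Hence the integer vector determines
$x$, and then $L$. For $L\le T$ this vector has norm $O(T)$, so there are $O(T^2)$
possible lengths.
\end{proof}

\end{document}
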